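\documentclass[10pt]{amsproc}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hdim}{\dim_{\mathrm{H}}}

\title[Intervals in projections of self-similar sets]
{Intervals in typical projections of planar self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost every projection of a planar self-similar set $K$ with $\hdim K>1$ contains an interval, and that the exceptional directions have Hausdorff dimension at most $2-\hdim K$. Neither a perturbation nor a separation condition is needed. We also show that after rotating one of the generating similarities by a typical small angle, every projection contains an interval.
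\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Length and interior of projections}
In this paper an \emph{iterated function system} (IFS) is a finite family $\mathcal F=\{f_a\}_{a\in\A}$ of contracting similarities of $\R^2=\C$. Rotations, reflections and overlaps are allowed. Its \emph{attractor}, the nonempty compact set with $K=\bigcup_a f_a(K)$, is a \emph{self-similar set}. The \emph{strong separation condition} (SSC) means that this union is disjoint. We write
\[
\Pi_\theta z=\operatorname{Im}(e^{-i\theta}z)
\]
for the orthogonal projection along the direction $\theta$.

Suppose that $\hdim K>1$. By Marstrand's theorem \cite{Mar}, $\Pi_\theta K$ has positive length for a.e.\ $\theta$. The exceptional directions have dimension at most $2-\hdim K$ for any Borel set \cite{Fal82}, and Shmerkin and Solomyak \cite{SS} proved that they have dimension zero for self-similar sets. Positive length in every direction was obtained by Rapaport \cite{Rap20} for homogeneous systems with the SSC and a typical linear part, and recently by Jin and Sahlsten \cite{JS} under a Diophantine condition on the rotations.

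Much less is known about intervals. The usual Fourier-analytic route to a continuous density requires dimension greater than $2$, and so does not apply to planar sets; see \cite{PSc}, \cite{FF}, \cite{ARW}. Dimension greater than $1$ is known to suffice for several random constructions, e.g.\ \cite{RS}, \cite{DSSS}. The closest deterministic result is due to Takahashi \cite{Tak}, who adapted the method of Moreira and Yoccoz \cite{MY}. He proved that if $K$ satisfies the open set condition, $\hdim K>1$ and $\epsilon>0$, then there is a self-similar set $\epsilon$-close to $K$ whose projections contain intervals outside a set of directions of measure less than $\epsilon$. This set is obtained by passing to a high iterate of the IFS and moving many of its maps independently. The problem of creating intervals by perturbing the original generators is left open in \cite{Tak}.

In this paper we show that for almost every direction no perturbation is necessary. We also solve the perturbation problem, for all directions at once.

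\subsection{Main results}

\begin{thm}\label{thm1}
Let $K\subset\R^2$ be a self-similar set with $\hdim K>1$. Then
\[
\hdim\{\theta\in[0,\pi):\Pi_\theta K\text{ contains no interval}\}\le 2-\hdim K .
\]
In particular, $\Pi_\theta K$ contains an interval for a.e.\ $\theta$.
\end{thm}

Given an IFS $\{f_a\}_{a\in\A}$, fix a letter $a_0$ such that $f_{a_0}$ preserves orientation. If there is no such letter, let $a_0$ be arbitrary. For $\varphi\in\R$ put $f^\varphi_{a_0}(z)=f_{a_0}(e^{i\varphi}z)$ and $f^\varphi_a=f_a$ for $a\ne a_0$. Let $K^\varphi$ be the attractor of $\{f_a^\varphi\}_{a\in\A}$.

\begin{thm}\label{thm2}
Let $\{f_a\}_{a\in\A}$ be an IFS with attractor $K$, and let $1<s<\hdim K$. Then there exists $\varphi_0>0$ such that, for all $\varphi\in(-\varphi_0,\varphi_0)$ outside a set of Hausdorff dimension at most $2-s$, the projection $\Pi_\theta K^\varphi$ contains an interval for \emph{every} $\theta$.
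\end{thm}

For small $\varphi$ the set $K^\varphi$ is $\epsilon$-close to $K$ in the sense of \cite{Tak}. Thus Theorem \ref{thm2} gives the main theorem of \cite{Tak} with no exceptional directions and without the open set condition. Both theorems follow from a statement about measures.

\begin{thm}\label{thm3}
Let $J$ be an interval, let $0<r<1$, and let $\tau_b:J\to\C$ $(b\in\B)$ be finitely many $C^1$ functions. Assume that $\{re^{i\varphi}z+\tau_b(\varphi)\}_{b\in\B}$ satisfies the SSC for all $\varphi\in J$, and that $d=\log|\B|/\log(1/r)>1$. Let $\mu_\varphi$ be the self-similar measure of this IFS with equal weights. Then
\[
\hdim\{(\varphi,\theta)\in J\times\R:\Pi_\theta\mu_\varphi\text{ has no H\"older continuous density}\}\le 2-d .
\]
\end{thm}

Theorem \ref{thm1} has consequences on the line. For example, if $C_r$ is the central Cantor set with ratio $r\in(1/4,1/2)$, then $C_r+tC_r$ contains an interval for a.e.\ $t$. We also obtain the following; compare \cite{FF}, where the corresponding hypothesis is $\sum r_a^2>1$.

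\begin{cor}\label{cor}
Let $r_a\in(0,1)$ $(a\in\A)$ satisfy $\sum_a r_a>1$. Then for Lebesgue a.e.\ $(t_a)\in\R^{\A}$, the attractor of $\{r_ax+t_a\}_{a\in\A}$ on $\R$ contains an interval.
\end{cor}

Exceptional directions do occur in Theorem \ref{thm1}, even when the rotations are dense. Hence the perturbation in Theorem \ref{thm2} cannot be omitted in that case either.

\begin{prop}\label{example}
There are IFSs $\{\lambda z+\tau_b\}_{b\in\B}$ with the SSC, with $\arg\lambda/\pi$ irrational, and with attractor $K$ of dimension arbitrarily close to $2$, such that $\Pi_\theta K$ has zero length for a dense $G_\delta$ set of $\theta$.
\end{prop}

\begin{rem}
We do not claim that the bound $2-\hdim K$ is sharp. In view of \cite{SS} one may expect the exceptional set in Theorem \ref{thm1} to have dimension zero. We have not been able to prove this.
\end{rem}

The one deep result that we use is Shmerkin's theorem on $L^q$ dimensions \cite{Sh19}. The renormalization operators are those of \cite{MY} and \cite{Tak}. Section \ref{construct} is modelled on Dolgopyat's method \cite{Dol}, and Lemma \ref{few} is a variant of the Erd\H{o}s--Kahane argument \cite{Erd}, \cite{Kah}. Splitting a self-similar measure into a convolution by skipping digits is also a known device, see e.g.\ \cite{Sh14}. The new point is to run the Erd\H{o}s--Kahane argument along each individual word, and then to count incidences between words and lines.

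\subsection{Structure of the paper}
In section \ref{homog} we reduce Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor} to Theorem \ref{thm3}, and introduce the renormalization operators. In section \ref{outline} we state the key proposition and deduce Theorem \ref{thm3} from it. In section \ref{construct} we construct majorants for the high frequency parts of the projected measures. They are used in section \ref{key_sec} to prove the key proposition. Proposition \ref{example} is proved in section \ref{ex_sec}.

\section{Homogeneous families and renormalization}\label{homog}

\subsection{Reduction to homogeneous families}
For a word $w=a_1\cdots a_n$ we write $f_w=f_{a_1}\circ\cdots\circ f_{a_n}$, and $r_w$ for the contraction ratio of $f_w$. The next lemma is a parametrized form of a standard one, cf.\ \cite{PSh}, \cite{Orp}.

\begin{lem}\label{subsystem}
In the setting of Theorem \ref{thm2} there exist $\varphi_0>0$, $\lambda\in\C$, an integer $p\neq0$ and a finite set $\mathcal W$ of words such that
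\begin{itemize}
\item[(i)] $f_w^\varphi$ has linear part $z\mapsto\lambda e^{ip\varphi}z$ for all $w\in\mathcal W$ and all $\varphi$;
\item[(ii)] $|\mathcal W||\lambda|^s>1$;
\item[(iii)] $\{f_w^\varphi\}_{w\in\mathcal W}$ satisfies the SSC for $|\varphi|<\varphi_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $s<s'<\hdim K$. For small $r>0$, the set $K$ contains at least $r^{-s'}$ points with mutual distances greater than $2r\operatorname{diam}K$. For each of them choose a word $w$ such that $f_w(K)$ contains the point and $r\min_a r_a<r_w\le r$. These sets $f_w(K)$ are disjoint, and the words have length $O(\log(1/r))$.

The linear part of $f_w^\varphi$, as a function of $\varphi$, is determined by how often each letter occurs in $w$ after an even number, and after an odd number, of orientation reversing letters. Hence at least $r^{-s'}(\log(1/r))^{-O(1)}$ of our words have the same linear part for all $\varphi$. We keep only these. If this linear part reverses orientation, append the same orientation reversing letter to all the words. The linear part now has the form $\lambda e^{ip\varphi}z$. If $p=0$, append $a_0$ when $f_{a_0}$ preserves orientation, and append $a_0b$ with a fixed $b\ne a_0$ otherwise. This makes $p=\pm1$.

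We have appended at most three letters, so (ii) holds if $r$ is small. By continuity the sets $f_w^\varphi(K^\varphi)$ remain disjoint for small $\varphi$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}, assuming Theorem \ref{thm3}]
Apply Theorem \ref{thm3} to the family in Lemma \ref{subsystem}, parametrized by its rotation angle $\arg\lambda+p\varphi$. Its attractor is contained in $K^\varphi$, and the support of a probability measure with continuous density contains an interval. Therefore
\[
\hdim\{(\varphi,\theta):|\varphi|<\varphi_0,\ \Pi_\theta K^\varphi\text{ contains no interval}\}\le2-s .
\]
Projecting this set to the $\varphi$-axis gives Theorem \ref{thm2}. Intersecting it with $\{\varphi=0\}$ and letting $s\uparrow\hdim K$ gives Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $r_a+r_b\ge1$ for some $a\ne b$, the attractor contains the interval between the fixed points of these two maps. So assume that $r_a+r_b<1$ for all $a\ne b$.

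We first allow $t\in\C^\A$ and recall the argument of \cite{Fal88}. The point with address $\omega$ is $\sum_a c_a(\omega)t_a$, with real coefficients $c_a(\omega)$. Let $\omega,\omega'$ have longest common prefix $v$, followed by the letters $a$ and $b$. Taking $t_b=1-r_b$ and all other translations zero, we see that $|c_b(\omega)-c_b(\omega')|\ge(1-r_a-r_b)r_v$. Let $\sum r_a^d=1$ and $1<s<\min\{d,2\}$. It follows that the $s$-energy of the self-similar measure with weights $r_a^d$, integrated over a bounded set of $t$, is at most a constant times $\sum_v r_v^{2d-s}<\infty$. So the planar attractor has dimension greater than $1$ for a.e.\ $t\in\C^\A$.

The translation vectors in $\R^\A$ whose attractor contains an interval form an $F_\sigma$ set. By Theorem \ref{thm1} and Fubini's theorem, there is a $\theta$ such that $(\Pi_\theta t_a)_{a\in\A}$ lies in this set for a.e.\ $t\in\C^\A$. Hence the set has full measure.
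\end{proof}

\subsection{Frostman exponents}
Consider a single IFS $\{\lambda z+\tau_b\}_{b\in\B}$ with $\lambda=re^{i\varphi}$ and $d=\log|\B|/\log(1/r)>0$. Its self-similar measure $\mu$ with equal weights is the law of $\sum_{j\ge0}\lambda^j\tau_{b_j}$, where the $b_j$ are independent and uniform on $\B$. For $w=b_0\cdots b_{n-1}$ put $z_w=\sum_{j<n}\lambda^j\tau_{b_j}$. We assume that for some $c>0$,
\begin{equation}\label{sep}
|z_w-z_{w'}|\ge cr^n\qquad\text{for all $n$ and all distinct }w,w'\in\B^n .
\end{equation}
Under the SSC this holds with $c$ the least distance between two first level pieces of the attractor. We need the following special case of \cite[Theorem 1.11]{Sh19}.

\begin{thm}[Shmerkin]\label{shm}
Suppose that either $\varphi/\pi$ is irrational and $\Theta=\R/2\pi\Z$, or $\varphi\in2\pi\Z$ and $\Theta$ is a single point. Assume that $\Pi_\theta\mu$ has no atoms for all $\theta\in\Theta$. Assume also that for a.e.\ $\theta\in\Theta$ (in the second case, for the point of $\Theta$),
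\begin{itemize}
\item[$(*)$] there is $R$ such that, for infinitely many $n$, we have $|\Pi_\theta(z_w-z_{w'})|\ge r^{Rn}$ for all distinct $w,w'\in\B^n$.
\end{itemize}
Then for every $q>1$, uniformly in $\theta\in\Theta$,
\[
\lim_{m\to\infty}\frac{-1}{(q-1)m}\log_2\sum_{j\in\Z}\Pi_\theta\mu\big([j2^{-m},(j+1)2^{-m})\big)^q=\min\{d,1\}.
\]
\end{thm}

\begin{lem}\label{frostman}
There is a set $Z\subset\R$ of Hausdorff dimension zero, empty if $\varphi/\pi$ is irrational, with the following property. For $\theta\notin Z$ and $\delta>0$ there is $C$ such that
\[
\Pi_{\theta-j\varphi}\mu(I)\le C|I|^{\min\{d,1\}-\delta}
\]
for all $j\in\Z$ and all intervals $I$ with $|I|\le1$.
\end{lem}

\begin{proof}
If $\varphi/\pi$ is rational, we first replace the IFS by an iterate without rotation. This does not change $\mu$. Let $Z_0$ be the set where $(*)$ fails. Given $R>1$ and $n$, by (\ref{sep}) the $\theta\in[0,2\pi]$ violating the inequality in $(*)$ lie in $O(|\B|^{2n})$ intervals of length $O(r^{(R-1)n})$. Hence $\hdim Z_0\le2d/(R-1)$ for every $R>1$, and so $\hdim Z_0=0$.

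In the irrational case let $\theta$ be arbitrary, and in the rational case let $\theta\notin Z_0$. Then for infinitely many $j$ the numbers $\Pi_\theta(\lambda^j\tau_b)$, $b\in\B$, are distinct. By L\'evy's criterion for infinite convolutions, $\Pi_\theta\mu$ has no atoms. Thus Theorem \ref{shm} applies. Bounding each term by the whole sum and taking $q$ large, we obtain the estimate uniformly on $\Theta$. In the rational case we take $Z=Z_0+\varphi\Z$, with the original angle $\varphi$, and use that $\theta-j\varphi$ takes finitely many values modulo $2\pi$.
\end{proof}

\subsection{Renormalization}

\begin{dfn}\label{normalized}
Let $0<\epsilon<\sigma\le1$. Let $J$ be a compact interval and let $t_a:J\to\C$ be $C^1$ functions. We call the family $\{\rho e^{i\alpha}z+t_a(\alpha)\}_{a\in\A}$, $\alpha\in J$, \emph{$(\sigma,\epsilon)$-normalized} if
\begin{itemize}
\item[(i)] $|t_a|\le1$ and $|t_a'|\le1$ on $J$;
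\item[(ii)] $|t_a-t_b|\ge200\rho$ on $J$ whenever $a\ne b$;
\item[(iii)] $|\A|=\rho^{-1-\sigma}$ and $\rho^\epsilon\le1/4$.
\end{itemize}
\end{dfn}

Fix such a family, and note that $\rho\le1/100$. Put $U=J\times\R$. On $U$ and on $U\times\R$ we use the maximum norm. For $u=(\alpha,\theta)\in U$ define
\[
Su=(\alpha,\theta-\alpha),\qquad X_a(u)=\Pi_\theta t_a(\alpha).
\]
The maps $S$, $S^{-1}$ and $X_a$ are $2$-Lipschitz. For a finite or infinite word $w=w_1w_2\cdots$ put $Y_w(u)=\sum_{j\ge0}\rho^jX_{w_{j+1}}(S^ju)$. Then
\begin{equation}\label{Y}
|Y_w(u)|\le2,\qquad|Y_w(u)-Y_w(u')|\le3|u-u'|.
\end{equation}
Let $\nu_u$ be the law of $Y_w(u)$ for a uniformly random infinite word $w$. It is the image under $\Pi_\theta$ of the self-similar measure with parameter $\alpha$, and
\begin{equation}\label{ss}
\nu_u=\frac1{|\A|}\sum_{a\in\A}\big(y\mapsto X_a(u)+\rho y\big)_*\,\nu_{Su}.
\end{equation}

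We think of a point $P=(u,x)\in U\times\R$ as the line $\{\Pi_\theta z=x\}$, together with the parameter $\alpha$. For $a\in\A$ the \emph{renormalization operator} is
\[
T_a(u,x)=\Big(Su,\ \frac{x-X_a(u)}\rho\Big).
\]
We say that $a$ is \emph{admissible} at $(u,x)$ if $|x-X_a(u)|\le3\rho$. Let $V$ be the set of $u\in U$ such that, for all $j\ge0$ and $x\in\R$, at most $\rho^{-\sigma-\epsilon}$ letters are admissible at $(S^ju,x)$.

\section{The key proposition and the proof of Theorem \ref{thm3}}\label{outline}

\subsection{Outline of the proof}
We use the convention $\widehat g(\xi)=\int g(y)e^{-i\xi y}dy$. A \emph{wave packet of frequency $\Xi$} is a Schwartz function $\psi$ with $\operatorname{supp}\widehat\psi\subset[\Xi-1,\Xi+1]$. Given a normalized family and a wave packet, put
\[
\psi_n(x)=\rho^{-n}\psi(\rho^{-n}x),\qquad F_n(u,x)=\nu_u*\psi_n(x).
\]
For $\delta>0$, let $\mathcal L_N$ be the set of $(u,x)$ such that $u\in V\cap(J\times[0,2\pi])$,
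\begin{equation}\label{tame}
\nu_u(I)\le\rho^{(1-\delta)N}\quad\text{for all intervals $I$ of length }\rho^N,
\end{equation}
and $|F_N(u,x)|\ge\rho^{\delta N}$. The following estimate is proved in section \ref{key_sec}.

\begin{prop}\label{key}
For every $(\sigma,\epsilon)$-normalized family there exist $\delta\in(0,\epsilon/4)$ and $\Xi_0>1$ with the following property. For every wave packet of frequency $\Xi\ge\Xi_0$ there is $C$ such that, for all large $N$, every $\rho^N$-separated subset of $\mathcal L_N$ has at most $C\rho^{-(1+57\epsilon/\sigma)N}$ elements.
\end{prop}

Here is the idea. The number $F_N(u,x)$ is an oscillatory sum over the roughly $\rho^{-\sigma N}$ cylinders of level $N$ that lie near the line $(u,x)$. If it is not small, then along many of the corresponding words there is almost no cancellation at almost every step. For a fixed word, this nearly determines the line. Since there are $\rho^{-(1+\sigma)N}$ words, at most about $\rho^{-N}$ lines can occur.

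This would still allow one such line in every direction. To exclude that, we write $\mu_\varphi=\mu_\varphi'*\mu_\varphi''$, where $\mu_\varphi'$ has dimension slightly greater than $1$. One bad line for $\mu_\varphi$ produces about $\rho^{-(d-1)N}$ parallel bad lines for $\mu_\varphi'$. So only about $\rho^{-(2-d)N}$ parameters $(\varphi,\theta)$ can be bad.

\begin{rem}
From now on $C$ denotes a positive constant which may change from line to line. It may depend on the family and on the wave packets, but never on $N$.
\end{rem}

\subsection{Splitting the measure}
We now prove Theorem \ref{thm3} assuming Proposition \ref{key}. We may assume that $J$ is compact, and consider only $\theta\in[0,2\pi]$. After scaling the plane, we may also assume that
\begin{equation}\label{scale}
\sum_{j\ge0}(j+1)r^j\max_{b,\varphi}\big(|\tau_b(\varphi)|+|\tau_b'(\varphi)|\big)\le1 .
\end{equation}
By the SSC and compactness, $d\le2$ and (\ref{sep}) holds with the same $c$ for all $\varphi\in J$. Choose integers $0<l<k$ such that
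\[
\sigma:=dl/k-1\in(0,1)\qquad\text{and}\qquad cr^{l-k}\ge200 .
\]
Since $d>1$, this can be done with $\sigma$ arbitrarily small. Put $\epsilon=\sigma^2$. We will show that the exceptional set has dimension at most $2-d+59\sigma$.

Split the series $\sum_j r^je^{ij\varphi}\tau_{b_j}(\varphi)$ into the terms with $j\bmod k\in\{0,\dots,l-1\}$ and the remaining terms. This gives $\mu_\varphi=\mu_\varphi'*\mu_\varphi''$. Both factors are self-similar measures with equal weights and linear part $r^ke^{ik\varphi}$. Their alphabets are $\B^l$ and $\B^{k-l}$, so their similarity dimensions are $1+\sigma$ and
\[
d''=d-1-\sigma\in(0,1).
\]
Both systems satisfy (\ref{sep}), as one sees by filling the omitted places with a fixed letter. Let $\mathcal Z$ be the set of $(\varphi,\theta)$ such that $\theta$ is exceptional in Lemma \ref{frostman} for $\mu_\varphi'$ or for $\mu_\varphi''$. Only countably many $\varphi$ occur in $\mathcal Z$, so $\hdim\mathcal Z=0$.

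Consider the $m$-th iterate of the IFS of $\mu_\varphi'$, and put
\[
\rho=r^{km},\qquad\alpha=km\varphi,\qquad\A=\B^{lm}.
\]
For large $m$ this is a $(\sigma,\epsilon)$-normalized family on the interval $kmJ$. Indeed, (i) follows from (\ref{scale}), and (iii) is clear. The translations involve only places $j<km+l-k$, so (\ref{sep}) gives $|t_a-t_b|\ge cr^{l-k}\rho\ge200\rho$. For $u=(km\varphi,\theta)$ we have $\nu_u=\Pi_\theta\mu_\varphi'$.

Moreover,
\begin{equation}\label{inV}
(\varphi,\theta)\notin\mathcal Z\quad\Longrightarrow\quad(km\varphi,\theta)\in V\text{ for all large }m .
\end{equation}
To see this, note that by (\ref{Y}) and (\ref{ss}) each letter admissible at $(S^ju,x)$ contributes $|\A|^{-1}$ to $\nu_{S^ju}([x-5\rho,x+5\rho])$. By Lemma \ref{frostman} the number of such letters is $O(|\A|\rho^{1-\epsilon/2})$, uniformly in $m$, $j$ and $x$. This is at most $\rho^{-\sigma-\epsilon}$ for large $m$.

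\subsection{The exceptional set}
Fix $m$ for which the family is normalized, and take $\delta$ and $\Xi_0$ from Proposition \ref{key}. Let $\chi$ be a smooth, even, real function with $\chi(\xi)=1$ for $|\xi|\le\Xi_0+1$ and $\chi(\xi)=0$ for $|\xi|\ge\Xi_0+2$. By a partition of unity there are finitely many wave packets $\psi^{(i)}$, of frequencies at least $\Xi_0$, whose Fourier transforms are real and add up to $\chi(\rho\xi)-\chi(\xi)$ on $\xi>0$. Every probability measure $\nu$ on $\R$ then satisfies, in the sense of distributions,
\begin{equation}\label{LP}
\nu=\nu*\check\chi+\sum_{N\ge0}\sum_i2\operatorname{Re}\big(\nu*\psi^{(i)}_N\big).
\end{equation}

Let $E_{m,i,N}$ be the set of $(\varphi,\theta)\in J\times[0,2\pi]$ such that
\begin{itemize}
\item[(a)] $u=(km\varphi,\theta)$ belongs to $V$ and satisfies (\ref{tame});
\item[(b)] $\Pi_\theta\mu_\varphi''(I)\le\rho^{(d''-\delta)N}$ for all intervals $I$ of length $\rho^N$;
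\item[(c)] $|\Pi_\theta\mu_\varphi*\psi^{(i)}_N(x)|>2\rho^{\delta N}$ for some $x\in\R$.
\end{itemize}

\begin{lem}\label{cover}
For large $N$, every $\rho^N$-separated subset of $E_{m,i,N}$ has at most $C\rho^{-(2-d+59\sigma)N}$ elements.
\end{lem}

\begin{proof}
Define $F_N$ and $\mathcal L_N$ using $\psi^{(i)}$. Let $(\varphi,\theta)\in E_{m,i,N}$, and let $u$ and $x$ be as in (a) and (c). We have
\[
\Pi_\theta\mu_\varphi*\psi^{(i)}_N(x)=\int F_N(u,x-y)\,d\Pi_\theta\mu_\varphi''(y),
\]
and $|F_N(u,\cdot)|\le C\rho^{-\delta N}$ by (\ref{tame}). Hence $\{y:(u,x-y)\in\mathcal L_N\}$ has $\Pi_\theta\mu''_\varphi$-measure at least $C^{-1}\rho^{2\delta N}$. By (b), it contains at least $C^{-1}\rho^{-(d''-3\delta)N}$ points which are $\rho^N$-separated.

Thus $n$ separated points of $E_{m,i,N}$ give at least $C^{-1}n\rho^{-(d''-3\delta)N}$ separated points of $\mathcal L_N$. The lemma follows from Proposition \ref{key}, since
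\[
1+57\sigma-d''+3\delta\le2-d+59\sigma .\qedhere
\]
\end{proof}

By Lemma \ref{cover}, the set
\[
\mathcal Z\cup\bigcup_{m,i}\limsup_{N\to\infty}E_{m,i,N}
\]
has Hausdorff dimension at most $2-d+59\sigma$. Let $(\varphi,\theta)$ lie outside this set, and choose $m$ by (\ref{inV}). By Lemma \ref{frostman}, (a) and (b) hold for all large $N$. So (c) fails for all $i$ and all large $N$.

Therefore, for $\nu=\Pi_\theta\mu_\varphi$, the $N$-th term of (\ref{LP}) is $O(\rho^{\delta N})$ uniformly on $\R$. By Bernstein's inequality its derivative is $O(\rho^{(\delta-1)N})$. So the series converges uniformly to a $\delta$-H\"older function, which is the density of $\Pi_\theta\mu_\varphi$. Letting $\sigma\to0$ proves Theorem \ref{thm3}.

\section{Construction of the majorants $M_n$}\label{construct}

In this section and the next we fix a $(\sigma,\epsilon)$-normalized family.

\subsection{A local norm}
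Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $L^2(\R,(1+y^2)^{-2}dy)$. From
\begin{equation}\label{peetre}
1+(y+z)^2\le2(1+y^2)(1+z^2)
\end{equation}
we get $\|g(\cdot-z)\|\le2(1+z^2)\|g\|$.

\begin{lem}\label{translate}
There is an absolute constant $c_0\ge1$ such that the following holds. If $g$ is the convolution of a finite measure with a wave packet of frequency $\Xi$, then
\[
|g(0)|\le c_0\|g\|\qquad\text{and}\qquad\|g(\cdot+s)-e^{i\Xi s}g\|\le c_0|s|\,\|g\|\quad(|s|\le1).
\]
\end{lem}

\begin{proof}
Fix a Schwartz function $\kappa$ with $\widehat\kappa=1$ on $[-1,1]$. Then $g(y)=\int g(y-z)e^{i\Xi z}\kappa(z)\,dz$. The first estimate follows from the Cauchy--Schwarz inequality. The second follows by applying Minkowski's inequality to
\[
g(y+s)-e^{i\Xi s}g(y)=\int g(y-z)e^{i\Xi(z+s)}\big(\kappa(z+s)-\kappa(z)\big)dz .\qedhere
\]
\end{proof}

We now fix the constants. Put
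\begin{equation}\label{constants}
L=\lceil2/\rho\rceil,\quad h_0=\frac12\Big(\frac\rho2\Big)^{L+1},\quad\eta=\frac1{50}\Big(\frac{\rho h_0}{|\A|^2}\Big)^2,\quad\Xi_0=\frac{10c_0}{\rho h_0},
\end{equation}
and choose $\delta\in(0,\epsilon/4)$ so small that
\begin{equation}\label{delta}
\rho^{-2\delta}(1-\eta)^\epsilon<1 .
\end{equation}
Let $\psi$ be a wave packet of frequency $\Xi\ge\Xi_0$, and write $\ell_n=\rho^n/\Xi$.

\subsection{Construction of $M_n$}
For $P=(u,x)$ and $n\ge0$, let $G_n(P)$ be the function $y\mapsto F_n(u,x+\rho^ny)$. Lemma \ref{translate} applies to it. By (\ref{ss}) and $(|\A|\rho)^{-1}=\rho^\sigma$,
\begin{equation}\label{rec}
G_n(P)=\rho^\sigma\sum_{a\in\A}G_{n-1}(T_aP)\qquad(n\ge1).
\end{equation}
Define
\[
M_n(u,x)=\max\Big\{\|G_n(u,x)\|,\ \sup_{0<|u'-u|\le\ell_n}\frac{\ell_n\|G_n(u',x)-G_n(u,x)\|}{8|u'-u|}\Big\},
\]
where $u'$ ranges over $U$. This is finite by (\ref{Y}). For $n\ge1$ put
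\[
Q_n(P)=\rho^\sigma\sum_{a\in\A}M_{n-1}(T_aP).
\]

The value $G_0(u,x)(y)$ is the expectation of $\psi(x+y-Y_w(u))$. By (\ref{Y}), its modulus and its Lipschitz constant in $u$ are at most $C(1+(x+y)^2)^{-2}$. Hence, by (\ref{peetre}),
\begin{equation}\label{M0}
M_0(u,x)\le C(1+x^2)^{-1}.
\end{equation}

The next lemma says that a small change of $P$ multiplies each term of (\ref{rec}) by a phase, up to a small error.

\begin{lem}\label{compare}
Let $n\ge1$, $P=(u,x)$ and $P'=(u',x')$. Assume that $|u'-u|=h\ell_n$ with $h\le1$, and that $|x'-x|\le3\ell_n$. Put
\[
\beta_a=\big(x'-x-X_a(u')+X_a(u)\big)/\ell_n .
\]
Then $|\beta_a|\le5$ and
\[
\|G_{n-1}(T_aP')-e^{i\beta_a}G_{n-1}(T_aP)\|\le\big(16\rho h+2c_0|\beta_a|/\Xi\big)M_{n-1}(T_aP).
\]
\end{lem}

\begin{proof}
The first assertion holds since $X_a$ is $2$-Lipschitz. Write $T_aP=(Su,x_a)$, $M=M_{n-1}(T_aP)$ and $g=G_{n-1}(Su',x_a)$. Since $|Su'-Su|\le2\rho h\ell_{n-1}$, the definition of $M_{n-1}$ gives
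\[
\|g-G_{n-1}(T_aP)\|\le16\rho hM .
\]
In particular $\|g\|\le2M$. Finally, $G_{n-1}(T_aP')=g(\cdot+\beta_a/\Xi)$, and we apply Lemma \ref{translate}.
\end{proof}

\begin{lem}\label{sub}
For $n\ge1$ we have $M_n(P)\le\max\{\|G_n(P)\|,Q_n(P)/2\}\le Q_n(P)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{compare} with $x'=x$. Then $|\beta_a|\le2h$, so
\[
\|G_{n-1}(T_aP')-G_{n-1}(T_aP)\|\le(2+16\rho+4c_0/\Xi)\,hM_{n-1}(T_aP).
\]
The bracket is at most $4$. By (\ref{rec}), $\|G_n(P')-G_n(P)\|\le4hQ_n(P)$. So the supremum in the definition of $M_n(P)$ is at most $Q_n(P)/2$. Also $\|G_n(P)\|\le Q_n(P)$ by (\ref{rec}).
\end{proof}

\subsection{Resonant points}
If $Q_n(P)>0$, we define a probability vector on $\A$ by
\[
p_n(P,a)=\rho^\sigma M_{n-1}(T_aP)/Q_n(P).
\]

\begin{dfn}
Let $n\ge1$. We say that $P$ is
\begin{itemize}
\item \emph{$n$-coherent} if $\|G_n(P)\|>(1-\eta)Q_n(P)$;
\item \emph{$n$-branching} if $Q_n(P)>0$ and at least two letters $a$ admissible at $P$ satisfy $p_n(P,a)\ge|\A|^{-2}$;
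\item \emph{$n$-resonant} if it is both $n$-coherent and $n$-branching.
\end{itemize}
\end{dfn}

By Lemma \ref{sub},
\begin{equation}\label{gain}
M_n(P)\le(1-\eta)Q_n(P)\qquad\text{if $P$ is not $n$-coherent.}
\end{equation}

\begin{lem}\label{repel}
There are no two $n$-resonant points $P=(\alpha,\theta,x)$ and $P'=(\alpha',\theta',x')$ such that
\[
h_0\ell_n\le|\theta-\theta'|\le\ell_n/2,\qquad|\alpha-\alpha'|\le\rho|\theta-\theta'|,\qquad|x-x'|\le3\ell_n .
\]
\end{lem}

\begin{proof}
Suppose that there are. We use the notation of Lemma \ref{compare}, so that $h=|\theta-\theta'|/\ell_n\in[h_0,1/2]$. With $\gamma=\rho^\sigma/Q_n(P)$, put
\[
\begin{aligned}
v_a&=\gamma G_{n-1}(T_aP),&p_a&=\gamma M_{n-1}(T_aP)=p_n(P,a),\\
v_a'&=\gamma G_{n-1}(T_aP'),\qquad&p_a'&=\gamma M_{n-1}(T_aP').
\end{aligned}
\]
Then $\|v_a\|\le p_a$ and $\|v_a'\|\le p_a'$. By Lemma \ref{compare} and the choice of $\Xi_0$,
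\begin{equation}\label{vv}
\|v_a'-e^{i\beta_a}v_a\|\le17\rho hp_a .
\end{equation}
In particular $\|\sum v_a'\|\le2$. Since $P'$ is coherent, it follows that $\sum p_a'\le4$.

Let $\mathbf e$ and $\mathbf e'$ be the unit vectors in the directions of $\sum v_a$ and $\sum v_a'$. Since $P$ is coherent, the nonnegative numbers $p_a-\operatorname{Re}\langle v_a,\mathbf e\rangle$ have sum less than $\eta$. Therefore
\[
\|v_a-p_a\mathbf e\|^2\le2p_a\big(p_a-\operatorname{Re}\langle v_a,\mathbf e\rangle\big)\le2\eta .
\]
In the same way $\|v_a'-p_a'\mathbf e'\|^2\le32\eta$.

Let $a\ne b$ be two letters given by the branching of $P$. By (\ref{constants}) we have $5\sqrt{2\eta}\le\rho hp_a$. Hence (\ref{vv}) gives $\|p_a'\mathbf e'-e^{i\beta_a}p_a\mathbf e\|\le18\rho hp_a$. Writing $\zeta=\langle\mathbf e',\mathbf e\rangle$, we obtain
\[
\big|(p_a'/p_a)\zeta-e^{i\beta_a}\big|\le18\rho h<1 .
\]
Thus $\zeta\ne0$ and $\big|\zeta/|\zeta|-e^{i\beta_a}\big|\le36\rho h$. The same holds for $b$, so $|e^{i\beta_a}-e^{i\beta_b}|\le72\rho h$. Since $|\beta_a-\beta_b|\le4h\le2$, we conclude that
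\begin{equation}\label{upper}
|\beta_a-\beta_b|\le36\pi\rho h<120\rho h .
\end{equation}

On the other hand, let $D=X_a-X_b$. Both letters are admissible at $P$, so $|D(u)|\le6\rho$. Hence $|D|\le10\rho$ on the segment from $u$ to $u'$. Since
\[
D^2+(\partial_\theta D)^2=|t_a-t_b|^2\ge(200\rho)^2,
\]
on this segment $\partial_\theta D$ has constant sign and modulus at least $190\rho$. Also $|\partial_\alpha D|\le2$. Therefore
\[
|\beta_a-\beta_b|=|D(u')-D(u)|/\ell_n\ge190\rho h-2\rho h,
\]
which contradicts (\ref{upper}).
\end{proof}

\section{Proof of the key proposition}\label{key_sec}

For $P=(u,x)$ and $w\in\A^N$, put $P_0=P$ and $P_j=T_{w_j}P_{j-1}$. Then $P_j=(S^ju,x_j)$, where
\begin{equation}\label{xj}
x_j=Y_{w_{j+1}\cdots w_N}(S^ju)+\rho^{N-j}x_N .
\end{equation}
We call a time $j\in\{0,\dots,N-1\}$ coherent, branching or resonant if $P_j$ is $(N-j)$-coherent, $(N-j)$-branching or $(N-j)$-resonant, respectively. We say that $w$ is \emph{good for $P$} if $|x_N|\le\rho^{-\epsilon N}$ and at most $9\epsilon N/\sigma$ times are not resonant.

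\subsection{Each point of $\mathcal L_N$ has many good words}

\begin{lem}\label{many}
If $N$ is large, then for every $P\in\mathcal L_N$ at least $C^{-1}\rho^{-(\sigma-\delta)N}$ words of $\A^N$ are good for $P$.
\end{lem}

\begin{proof}
By Lemma \ref{translate}, $M_N(P)\ge c_0^{-1}|F_N(P)|\ge c_0^{-1}\rho^{\delta N}$. Choose a random word by letting $w_{j+1}$ have distribution $p_{N-j}(P_j,\cdot)$, given $w_1,\dots,w_j$. This is well defined, since at each step $Q_{N-j}(P_j)\ge M_{N-j}(P_j)>0$. For a word of positive probability,
\[
\PP(w)=\rho^{\sigma N}\,\frac{M_0(P_N)}{M_N(P)}\prod_{j=0}^{N-1}\frac{M_{N-j}(P_j)}{Q_{N-j}(P_j)} .
\]
Let $n_1(w)$ be the number of times that are not coherent. By Lemma \ref{sub}, (\ref{M0}) and (\ref{gain}),
\begin{equation}\label{prob}
\PP(w)\le C\rho^{(\sigma-\delta)N}(1+x_N^2)^{-1}(1-\eta)^{n_1(w)} .
\end{equation}
In particular $\PP(w)\le C\rho^{(\sigma-\delta)N}$. So it suffices to show that $w$ is good with probability at least $1/2$.

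Consider the words for which $x_N$ lies in a given interval of length $1$. By (\ref{xj}) with $j=0$ and by (\ref{Y}), each of them contributes mass $|\A|^{-N}$ to the $\nu_u$-measure of one fixed interval of length $5\rho^N$. By (\ref{tame}) there are at most $5\rho^{-(\sigma+\delta)N}$ such words. Summing (\ref{prob}) over unit intervals, we get
\begin{equation}\label{two}
\begin{aligned}
\PP(n_1\ge\epsilon N)&\le C\rho^{-2\delta N}(1-\eta)^{\epsilon N},\\
\PP(|x_N|>\rho^{-\epsilon N})&\le C\rho^{(\epsilon-2\delta)N}.
\end{aligned}
\end{equation}
Both bounds tend to $0$, by (\ref{delta}) and $\delta<\epsilon/4$.

It remains to treat branching. Let $N'=\lfloor(1-\epsilon)N\rfloor$, and let $n_2(w)$ be the number of times $j<N'$ that are not branching. Let $\Omega$ be the set of words such that $w_{j+1}$ is admissible at $P_j$ for all $j<N'$. If $|x_N|\le\rho^{-\epsilon N}$, then (\ref{xj}) gives $|x_j|\le3$ for $j\le N'$, and so $w\in\Omega$.

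Put $\Lambda=\rho^{-(\sigma+\epsilon)/2}$, and consider the sum of $p_{N-j}(P_j,a)^{1/2}$ over the letters admissible at $P_j$. Since $u\in V$, this sum is at most $\Lambda$ by the Cauchy--Schwarz inequality. If the time $j$ is not branching, it is at most
\[
1+|\A|\cdot|\A|^{-1}=2\le\rho^{\sigma/2}\Lambda .
\]
The sum over all letters is always at most $|\A|^{1/2}\le\rho^{-1}$. Summing successively over $w_N,\dots,w_1$, we obtain
\[
\sum_{w\in\Omega}\PP(w)^{1/2}\rho^{-\sigma n_2(w)/2}\le\Lambda^{N'}\rho^{-(N-N')}\le C\rho^{-(\sigma+3\epsilon)N/2}.
\]
Since $\PP(w)^{1/2}\le C\rho^{(\sigma-\delta)N/2}$, it follows that
\begin{equation}\label{three}
\PP\big(w\in\Omega,\ n_2\ge6\epsilon N/\sigma\big)\le C\rho^{(\sigma-\delta)N/2}\rho^{3\epsilon N}\rho^{-(\sigma+3\epsilon)N/2}\le C\rho^{\epsilon N}.
\end{equation}

Outside the three events in (\ref{two}) and (\ref{three}), the number of times that are not resonant is at most
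\[
n_1+n_2+(N-N')\le\epsilon N+6\epsilon N/\sigma+\epsilon N+1\le9\epsilon N/\sigma
\]
for large $N$. Such a word is good.
\end{proof}

\subsection{Each word is good for few points}

\begin{lem}\label{few}
Let $w\in\A^N$. Let $\mathcal P\subset J\times[0,2\pi]\times\R$ be a $\rho^N$-separated set such that $w$ is good for every $P\in\mathcal P$. Then $|\mathcal P|\le C\rho^{-56\epsilon N/\sigma}$.
\end{lem}

\begin{proof}
Divide $[-\rho^{-\epsilon N},\rho^{-\epsilon N}]$ into at most $C\rho^{-\epsilon N}$ intervals of length at most $1/\Xi$. Classify the points of $\mathcal P$ by the interval containing $x_N$ and by the set of resonant times. There are at most $C\rho^{-\epsilon N}2^N\le C\rho^{-3\epsilon N/2}$ classes. Fix a class $\mathcal E$, and let $\mathcal R$ be its set of resonant times.

For $P,P'\in\mathcal E$ and $0\le j\le N$, put
\[
d_j=d_j(P,P')=|S^ju-S^ju'|/\ell_{N-j}.
\]
Since $S$ and $S^{-1}$ are $2$-Lipschitz,
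\begin{equation}\label{dj}
(\rho/2)\,d_{j-1}\le d_j\le2\rho\,d_{j-1}.
\end{equation}
By (\ref{xj}) and (\ref{Y}),
\begin{equation}\label{dx}
|x_j-x_j'|\le(3d_j+1)\,\ell_{N-j}.
\end{equation}

Call $j\in\{1,\dots,N\}$ \emph{rigid} if both $j$ and $j+L$ belong to $\mathcal R$. We claim that for rigid $j$,
\begin{equation}\label{rigid}
d_j\le1/2\quad\Longrightarrow\quad d_{j-1}\le1/2 .
\end{equation}
Suppose not. Then by (\ref{dj}), both $d_j$ and $d_{j+L}$ lie in $[h_0,1/2]$. The second coordinates of $S^ju-S^ju'$ and $S^{j+L}u-S^{j+L}u'$ differ by $L|\alpha-\alpha'|$. So for some $i\in\{j,j+L\}$, the second coordinate of $S^iu-S^iu'$ has modulus at least
\[
L|\alpha-\alpha'|/2\ge|\alpha-\alpha'|/\rho .
\]
This modulus is then equal to $d_i\ell_{N-i}$. Together with (\ref{dx}), this shows that the $(N-i)$-resonant points $P_i$ and $P_i'$ contradict Lemma \ref{repel}. The claim follows.

Let $k_j$ be the least number of subsets of $\mathcal E$ of $d_j$-diameter at most $1/2$ needed to cover $\mathcal E$. The set $S^N(J\times[0,2\pi])$ has diameter at most $CN$, so $k_N\le CN^2$. If $j$ is rigid, then $k_{j-1}\le k_j$ by (\ref{rigid}). For any $j$, a set of $d_j$-diameter at most $1/2$ has $d_{j-1}$-diameter at most $1/\rho$, and hence
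\[
k_{j-1}\le\lceil2/\rho\rceil^2k_j\le\rho^{-3}k_j .
\]
At most $18\epsilon N/\sigma+L+2$ indices are not rigid. Therefore $k_0\le CN^2\rho^{-54\epsilon N/\sigma}$.

By (\ref{dx}), two points of $\mathcal E$ with $d_0\le1/2$ are at distance at most $3\ell_N<\rho^N$, so they coincide. Thus $|\mathcal E|\le k_0$. Multiplying by the number of classes proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\mathcal P$ be a $\rho^N$-separated subset of $\mathcal L_N$. We count the pairs $(P,w)\in\mathcal P\times\A^N$ such that $w$ is good for $P$. By Lemmas \ref{many} and \ref{few},
\[
|\mathcal P|\,\rho^{-(\sigma-\delta)N}\le C\rho^{-(1+\sigma)N}\rho^{-56\epsilon N/\sigma}.
\]
Since $\delta<\epsilon/\sigma$, we obtain $|\mathcal P|\le C\rho^{-(1+57\epsilon/\sigma)N}$. This proves Proposition \ref{key}, and with it Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}. \qed

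\section{An example with dense rotations}\label{ex_sec}

The following construction is a version for sets of the examples of singular projected measures in \cite{NPS} and \cite{Rap17}, and it uses the same Baire category argument.

\begin{proof}[Proof of Proposition \ref{example}]
Let $q$ be a large integer and $\beta=q+i$. Let $K$ be the attractor of the maps
\[
z\mapsto(z+t)/\beta,\qquad t\in\Z[i],\quad|t|\le q/20 .
\]
Then $K\subset\{|z|\le1/10\}$. So the SSC holds, and $\hdim K\to2$ as $q\to\infty$. The only roots of unity in $\mathbb Q(i)$ are $\pm1$ and $\pm i$. Hence $\beta/\bar\beta$ is not a root of unity, and $\arg\beta/\pi$ is irrational.

It follows that the set of $\theta$ such that
\[
\big|e^{-i\theta}-(\beta/|\beta|)^n\big|<|\beta|^{-n}
\]
for infinitely many $n$ is a dense $G_\delta$ set. Since $\beta^nK\subset\Z[i]+K$, for such $\theta$ and $n$ we have
\[
|\beta|^n\,\Pi_\theta K\subset\Z+[-1/5,1/5].
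\]
Therefore $\Pi_\theta K$ has no Lebesgue density point, and so it has zero length.
\end{proof}

\end{document}
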